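\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\GK}{\Gamma_K}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Fl}{\overline{\mathbb{F}}_\ell}
\def\co{\colon\thinspace}

\begin{document}

\title{Knot complements, cyclic commensurability, and rigid cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hyperbolic knot complement in $S^3$ with hidden symmetries is cyclically commensurable with no other knot complement, as conjectured by Boileau, Boyer, Cebanu, and Walsh. In particular, a hyperbolic knot with a lens space surgery has no hidden symmetries. The main step locates the meridian of a knot in the translation lattice of a rigid cusp, with no assumption on traces or on essential surfaces.
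\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Hyperbolic 3-orbifolds with a finite sheeted cover in common are called \emph{commensurable}. Reid and Walsh conjectured that a commensurability class contains no more than three complements of hyperbolic knots in $S^3$ (see \cite[Conj 5.2]{RW}). Boileau, Boyer, Cebanu, and Walsh showed that there are only two ways for distinct knot complements to be commensurable (see \cite[Thm 1.4]{BBCW}). They may be \emph{cyclically commensurable}, meaning that they have a common finite cyclic cover, or equivalently a common cyclic quotient. This is what a lens space surgery produces. Or they may admit \emph{hidden symmetries}, which for a knot complement amounts to covering an orbifold with a rigid cusp (see \cite[Prop 9.1]{NR}).

Conjecture 4.14 of \cite{BBCW} asserts that the two phenomena never occur together. Hoffman proved this for small knots \cite[Thm 1.1]{H}. His theorem was extended in \cite[Thm 1.7]{BBCW2} to AP knots, those for which every closed essential surface in the complement carries an accidental parabolic. Both proofs depend on the knot group having integral traces. More recently, Mondal excluded hidden symmetries for the knot complements that cover fillings of the Berge manifold or of the $(-2,3,8)$ pretzel link complement \cite[Thm 9.1]{Mondal}. On the other hand, DeBlois, Gharagozlou, and Hoffman found knot complements with hidden symmetries that contain closed embedded totally geodesic surfaces \cite{DGH}, so hidden symmetries do occur outside the class of AP knots. We prove the conjecture in full.

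\begin{thm}\label{mainthm1}
A hyperbolic knot complement that admits hidden symmetries is cyclically commensurable with no other knot complement.
\end{thm}

\begin{cor}\label{cor:lens}
A hyperbolic knot in $S^3$ with a non-trivial lens space surgery has no hidden symmetries, and its commensurability class contains at most three knot complements.
\end{cor}

The corollary applies to every hyperbolic Berge knot, and it does not depend on the Berge conjecture. We deduce Theorem \ref{mainthm1} from the following restriction on all knots with hidden symmetries. In it, we regard the translations of a cusp as complex numbers.

\begin{thm}\label{mainthm2}
Suppose a hyperbolic knot complement $S^3-K$ covers an orientable orbifold $Q$ with a rigid cusp, and let $\mu$ be a meridian of $K$.
\begin{enumerate}
\item If the cusp is $S^2(2,3,6)$ or $S^2(2,4,4)$, then $\mu$ is a shortest translation in the peripheral subgroup of $Q$.
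\item If the cusp is $S^2(3,3,3)$, then $\mu$ is $(\sqrt{-3})^j$ times a shortest translation, for some $j\geq 0$.
\end{enumerate}
\end{thm}

Our starting point is an idea of Hoffman \cite[Lem 3.2]{H}: a meridian cannot be divisible by a prime, because reduction modulo that prime would kill the knot group. Without integral traces there is no such reduction, and we construct a substitute for it. We cut $Q$ along turnovers and divide the pieces into small and large ones. A small piece has representations with prescribed traces along its singular edges, and these can be reduced. For a large piece, we change all labels of the singular set to $2$ and use the geometry of the resulting orbifold to obtain an action on a CAT(0) space. The two constructions can be glued because irreducible pairs in $SL(2)$ satisfy Gromov's flag condition.

In $\S$\ref{sect:background} we collect facts on rigid cusped orbifolds and define the pieces, and in $\S$\ref{sect:quotients} we construct quotients of their fundamental groups. Theorem \ref{mainthm2} is proved in $\S$\ref{sect:Thm2Proof}, and Theorem \ref{mainthm1} and its corollary in $\S$\ref{sect:Thm1Proof}. We discuss what remains open in $\S$\ref{sect:remarks}.

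\section{Background}\label{sect:background}

All 3-orbifolds are orientable. Our reference for their topology is \cite{BMP}. We write $D_n$ for the dihedral group of order $2n$, and $\mathbb{A}$ for the ring of algebraic integers in $\C$.

From here to the end of $\S$\ref{sect:Thm2Proof}, $Q=\Hth/\Gamma$ is an orbifold with a rigid cusp that is covered by a knot complement $S^3-K=\Hth/\GK$, with $\GK\subset\Gamma\subset PSL(2,\C)$.

\subsection{Rigid cusps}\label{sect:cusps}

A \emph{turnover} is a sphere with three cone points. A cusp is \emph{rigid} if its cross section is a turnover, necessarily $S^2(3,3,3)$, $S^2(2,4,4)$ or $S^2(2,3,6)$. We set $m=3,4,6$ in these respective cases, and $\OO=\Z[e^{2\pi i/m}]$.

Place the cusp at $\infty$. Let $P$ be the stabilizer of $\infty$ in $\Gamma$, and let $\Lambda$ be its translation subgroup, which has index $m$. After conjugation, $\Lambda$ is the group of translations by elements of $\OO$, and we identify $\Lambda$ with $\OO$. The shortest translations are then the units, and every ideal of $\OO$ is a normal subgroup of $P$. We take the meridian $\mu$ of $K$ to lie in $\Lambda$.

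The group $P$ is generated by rotations $x,y,z$ about the corners of a Euclidean triangle, with $xyz=1$. Each element of $P-\Lambda$ is conjugate to a power of one of them. For $m=3,4,6$ the triangle has perimeter
\begin{equation}\label{eq:perimeter}
\sqrt3,\qquad 1+\tfrac{1}{\sqrt2},\qquad \tfrac{1+\sqrt3}{2}.
\end{equation}

As $S^3-K$ has one cusp, $\Gamma=\GK P$. Moreover $\mu$ normally generates $\GK$. So if a homomorphism of $\Gamma$ kills $\mu$, then it kills $\GK$, and its image is the image of $P$.

\begin{lem}\label{lem:normal}
If $N$ is a normal subgroup of $\Gamma$ containing $\mu$, then $N\cap P\not\subset\Lambda$.
\end{lem}

\begin{proof}
Since $\GK\subset N$, the orbifold $\Hth/N$ has finite volume and one cusp. If $N\cap P\subset\Lambda$, its underlying space is the interior of a compact orientable manifold whose boundary is a torus, and whose first rational homology is $H_1(N;\Q)$. By duality, the kernel of $H_1(N\cap P;\Q)\to H_1(N;\Q)$ is a line in $\Lambda\otimes\Q$. This line is invariant under conjugation by $P$. But a rotation of order $m\geq3$ preserves no line.
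\end{proof}

\subsection{The isotropy graph}\label{sect:graph}

The group $\Gamma$ is normally generated by $P$, and hence by elements of finite order. By the Poincar\'e conjecture, the underlying space of $Q$ is an open ball (see \cite[Prop 2.3]{H}, \cite[Cor 4.11]{BBCW}). Adding a point $v_\infty$ at the cusp, we obtain $S^3$ together with a trivalent graph $\Sigma$, the closure of the singular set, of which $v_\infty$ is a vertex. We do not assume that $\Sigma$ is connected, and we count circle components as edges.

Each edge $e$ has a label $n_e\geq2$ and a meridian $x_e$. The group $\Gamma$ is the quotient of $\pi_1(S^3-\Sigma)$ by the relations $x_e^{n_e}=1$. The vertices other than $v_\infty$ are called \emph{finite}. Their labels are $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$.

The next lemma is due to Hoffman \cite[$\S$5]{H}. We include a short proof.

\begin{lem}\label{lem:degree}
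If $m=3$, then the degree of every finite manifold cover of $Q$ is divisible by $4$.
\end{lem}

\begin{proof}
The order of each finite subgroup of $\Gamma$ divides the degree. If the degree is not divisible by $4$, then every finite vertex has labels $(2,2,n)$ with $n$ odd. There is at least one finite vertex, because a trivalent graph has an even number of vertices. So the edges with even labels form a non-empty link that misses $v_\infty$. Linking number with it defines a surjection $\Gamma\to\Z/2\Z$ that kills $P$. This is impossible, as $P$ normally generates $\Gamma$.
\end{proof}

We use the orbifold theorem in the following forms (see \cite{BLP}, \cite{BMP}). A compact 3-orbifold with no bad 2-suborbifold is finitely covered by a manifold, so its isotropy groups inject into its fundamental group. A compact, irreducible, topologically atoroidal 3-orbifold is geometric. An orientation preserving, non-free action of a finite group on $S^3$ is conjugate to an orthogonal one.

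\subsection{Cutting along turnovers}\label{sect:pieces}

As in Dunbar \cite{Dunbar}, choose a maximal family $\mathcal{B}$ of disjoint, pairwise non-parallel, embedded hyperbolic turnovers in $Q$. It is finite by Haken finiteness, and it may be empty. Each member separates. Thus $\mathcal{B}$ cuts $Q$ into \emph{pieces} $Q_0,\dots,Q_s$, where $Q_0$ contains the cusp, and $\Gamma$ is the fundamental group of a tree of groups with vertex groups $\pi_1^{orb}(Q_i)$.

Collapse each boundary sphere of $Q_i$ to a point, and add $v_\infty$ if $i=0$. The result is $S^3$ with a labeled trivalent graph $\Sigma_i$. A vertex of $\Sigma_i$ is a finite vertex of $\Sigma$, or is $v_\infty$, or corresponds to a member of $\mathcal{B}$.

Let $E_i$ be the exterior of $\Sigma_i$. Its boundary is made up of a pair of pants for each vertex, and an annulus or torus for each edge. We denote by $F_u=\langle x,y,z\mid xyz\rangle$ the group of the pair of pants at the vertex $u$, generated by its three meridians. Given a homomorphism of $\pi_1(E_i)$, we call its composite with $F_u\to\pi_1(E_i)$ its \emph{restriction} to $F_u$. Note that $\pi_1^{orb}(Q_i)$ is the quotient of $\pi_1(E_i)$ by the relations $x_e^{n_e}=1$.

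Call a ball in $S^3$ \emph{trivial} if it misses $\Sigma_i$, or is a regular neighborhood of a point of $\Sigma_i$ in the pair $(S^3,\Sigma_i)$.

\begin{lem}\label{lem:trivial}
A sphere meeting $\Sigma_i$ transversely in at most three points bounds a trivial ball.
\end{lem}

\begin{proof}
Regard the sphere as a suborbifold $S$ of $Q_i\subset Q$. If $\chi(S)>0$, then $S$ bounds the quotient of a ball in $Q$. If $\chi(S)=0$, then $S$ cuts off a neighborhood of the cusp. Neither region contains a hyperbolic turnover, so each lies in $Q_i$. If $\chi(S)<0$, then by maximality $S$ is parallel to a member of $\mathcal{B}$. The product region between them contains no other member, so it too lies in $Q_i$. In each case the region becomes a trivial ball.
\end{proof}

Let $W_i$ be the closed orbifold with underlying space $S^3$, singular set $\Sigma_i$, and \emph{all labels equal to $2$}. By Lemma \ref{lem:trivial}, it is irreducible and has no bad 2-suborbifold. We call the piece $Q_i$ \emph{large} if $W_i$ contains a closed, orientable, incompressible 2-suborbifold with $\chi\leq0$, and \emph{small} otherwise.

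\section{Quotients of the groups of the pieces}\label{sect:quotients}

\subsection{Flag triples}

Let $x,y,z$ be non-trivial elements of a group, with $xyz=1$. We call them a \emph{flag triple} if the equation
$$XYZ=1,\qquad X\in\langle x\rangle,\ Y\in\langle y\rangle,\ Z\in\langle z\rangle$$
has no solutions other than $(1,1,1)$ and $(x,y,z)$.

Suppose $x,y,z$ generate a finite group $G$. They determine a regular cover $L\to S^2$ with group $G$, branched over three points. Divide $S^2$ into an upper and a lower triangle with corners at these points, and lift this division to $L$.

\begin{lem}\label{lem:link}
If $x,y,z$ is a flag triple, then $L$ is a flag simplicial complex. Hence $L$ is CAT(1) when each triangle is given the metric of a spherical triangle with three right angles.
\end{lem}

\begin{proof}
The upper triangles are indexed by $G$, with the triangle $g$ having vertices $g\langle x\rangle$, $g\langle y\rangle$, $g\langle z\rangle$. Each edge lies in exactly one upper triangle. The flag condition implies that the three cyclic groups meet pairwise trivially, so no two edges have the same endpoints.

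A cycle of length three has one edge of each of the types $zx$, $xy$, $yz$. If these lie in the upper triangles $g_1,g_2,g_3$, then $(g_1^{-1}g_2,\,g_2^{-1}g_3,\,g_3^{-1}g_1)$ solves the equation above. So an edge of type $zx$ lies in at most two such cycles. The boundaries of the two triangles adjacent to it are two such cycles, and they are distinct because all vertices have valence at least $4$. Thus every cycle of length three bounds a unique triangle. No four vertices are pairwise adjacent, as there are only three types of vertex. The last assertion is Gromov's lemma \cite[II.5.18]{BH}.
\end{proof}

\begin{lem}\label{lem:flag}
The following are flag triples.
\begin{enumerate}
\item The images in $PGL(2,\mathbb{F})$ of $x$, $y$ and $z=(xy)^{-1}$, where $\mathbb{F}$ is an algebraically closed field and $x,y\in SL(2,\mathbb{F})$ have no common eigenvector.
\item The images in $P/I$ of the generators $x,y,z$ of $P$, where $I\subset\OO$ is a non-zero ideal of norm at least $4$.
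\end{enumerate}
\end{lem}

\begin{proof}
(1) The matrices $1,x,y,xy$ span the algebra generated by $x$ and $y$. By Burnside's theorem this is the full matrix algebra, so they are a basis. In particular $x,y,z$ are not scalar. By the Cayley--Hamilton theorem, we may write $X=a+bx$ and $Y=c+dy$, and $Z^{-1}$ lies in the span of $1$ and $xy$. If $XY$ is proportional to $Z^{-1}$, then $bc=ad=0$. Hence $b=d=0$ or $a=c=0$, and these are the two permitted solutions.

(2) Let $A,B,C$ be the centers of $x,y,z$. Suppose that in $P$ the product $XYZ$ is the translation by $\lambda\in I$. Then
$$|\lambda|=|XY(C)-C|\leq|XY(C)-X(B)|+|X(B)-A|+|A-C|.$$
The right side is the perimeter of $ABC$, which is less than $2$ by \eqref{eq:perimeter}. So $\lambda=0$. Now the point $Y(C)=X^{-1}(C)$ has the same distances from $A$ and $B$ as $C$ does. There are only two such points, and each determines $(X,Y,Z)$.
\end{proof}

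\subsection{Large pieces}

Non-positively curved branched covers and cone fillings are familiar tools (see \cite{GT}, \cite{CD}, \cite{FM}). Here we apply them to the geometry of $W_i$, rather than to that of $Q$.

\begin{prop}\label{prop:large}
Let $Q_i$ be large. Suppose we are given an integer $k_e\geq2$ for each edge $e$ of $\Sigma_i$, and a normal subgroup $N_u\subset F_u$ of finite index for each vertex $u$. Assume that in each $F_u/N_u$ the three meridians form a flag triple and have the orders $k_e$ of their edges. Then there is a homomorphism of $\pi_1(E_i)$ that kills every $x_e^{k_e}$, and whose restriction to each $F_u$ has kernel exactly $N_u$.
\end{prop}

\begin{proof}
Cut $W_i$ along a maximal family of disjoint, non-parallel, incompressible, orientable Euclidean 2-suborbifolds. Let $V$ be one of the resulting components.

\textbf{Step 1: a metric on $V$.}
By the orbifold theorem $V$ is geometric. If $\partial V\neq\emptyset$, then either its interior is hyperbolic of finite volume, or it has an $\mathbb{E}^3$ or $\mathbb{H}^2\times\R$ structure with totally geodesic boundary. If $\partial V=\emptyset$, then $V=W_i$ contains an incompressible 2-suborbifold with $\chi<0$, since $Q_i$ is large. So its group contains a closed hyperbolic surface group, and its geometry is $\Hth$ or $\mathbb{H}^2\times\R$.

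In the $\mathbb{H}^2\times\R$ case we change the metric. Here $V=(\widetilde Z\times\R)/\Delta$, where $Z$ is the base of a Seifert fibration, $\chi(Z)<0$, and $\Delta$ preserves the product structure. The orbifold $Z$ has a metric with geodesic boundary that is flat except for a cone point of angle $2\pi(1-\chi(Z))>2\pi$ at one regular interior point. Indeed, pass to a finite regular cover by an orientable surface and double it if it has boundary. In the given conformal class there is a flat metric with the required cone angles, unique up to scale \cite{Troyanov}, and uniqueness allows it to descend. Lift this metric to $\widetilde Z$. The group $\Delta$ still acts isometrically on $\widetilde Z\times\R$. The new metric on $V$ has curvature $\leq0$, and is flat off one regular fiber, which misses the singular set.

In the non-hyperbolic cases, attach a metric product $T\times[0,\infty)$ to each boundary component $T$. In every case the interior of $V$ now has a complete orbifold metric of curvature $\leq0$. Near the singular set it has constant curvature $\kappa\in\{0,-1\}$, and each end is a hyperbolic cusp or a flat product.

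\textbf{Step 2: new local groups.}
We keep the underlying metric space and change the charts along the singular set. A point in the interior of an edge $e$ has a neighborhood that is a ball in the $\kappa$-cone over the spherical suspension of a circle of length $\pi$. We take as a chart the corresponding ball for a circle of length $k_e\pi$, with the group $\Z/k_e\Z$. A vertex $u$ has a neighborhood that is a ball in the $\kappa$-cone over $S^2(2,2,2)$, which is the double of a spherical triangle with three right angles. We take as a chart the corresponding ball in the cone over the complex $L$ of $F_u/N_u$, with the group $F_u/N_u$. These charts are compatible because the meridians have orders $k_e$ in $F_u/N_u$.

This defines a complete Hausdorff orbispace $V'$ with finite local groups. The new links are CAT(1), since $k_e\pi\geq2\pi$ and by Lemma \ref{lem:link}. So the new charts are CAT($\kappa$) by Berestovskii's theorem \cite[II.3.14]{BH}.

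By the developability theorem \cite[III.$\mathcal{G}$.2.15]{BH}, a connected, complete, Hausdorff orbispace of curvature $\leq0$ is the quotient of a complete CAT(0) space by a group of isometries. Write $V'=X/G_V$ in this way. The action is free over the regular part, so we get a homomorphism $\pi_1(V-\Sigma_i)\to G_V$. The local groups of $V'$ are the point stabilizers in $G_V$. So this homomorphism kills each $x_e^{k_e}$, and it has kernel $N_u$ on $F_u$ for each vertex $u$ in $V$.

\textbf{Step 3: gluing.}
Let $T$ be a component of $\partial V$, and let $T'$ be $T$ with its cone points relabeled by the numbers $k_e$. Take a closed neighborhood $T'\times[0,\infty)$ of the corresponding end of $V'$, bounded by a horospherical or flat cross section far out in the end. It is locally convex, because a slightly larger such neighborhood retracts onto it without increasing lengths. Each component of its preimage in $X$ is therefore convex \cite[II.4.14]{BH}, and in particular simply connected. Hence $\pi_1^{orb}(T')$ injects into $G_V$.

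The group $\pi_1^{orb}(T')$ is the same from both sides of $T$, and $T$ separates $S^3$. So the $G_V$ form a tree of groups with edge groups $\pi_1^{orb}(T')$. By van Kampen's theorem, $\pi_1(E_i)$ maps to the fundamental group of this tree of groups. Each $G_V$ injects into that group, so the map has the required properties.
\end{proof}

\subsection{Small pieces}

For small pieces we use the theory of Culler and Shalen \cite{CS}. Similar arguments appear in proofs of the orbifold theorem (see \cite{BP}).

\begin{lem}\label{lem:tree}
Let $Q_i$ be small. If $\pi_1(E_i)$ acts on a simplicial tree without inversions and each meridian fixes a vertex, then the whole group fixes a vertex.
\end{lem}

\begin{proof}
Each $F_u$ fixes a vertex, since $x$, $y$ and $xy$ do \cite[I.6.5]{Serre}. Hence there is an equivariant map from the universal cover of $E_i$ to the tree which sends each lift of a boundary pair of pants to a vertex, and which is constant on the lifts of the meridian circles that foliate the boundary annuli and tori. Make it transverse to the midpoints of the edges. Their preimage gives a surface in $E_i$ whose boundary consists of meridians. Capping these off, we obtain a closed surface $S\subset S^3$ transverse to $\Sigma_i$ with the following property:
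\begin{center}
$(*)$\quad the group of each component of $S^3-(\Sigma_i\cup S)$ fixes a vertex.
\end{center}

We simplify $S$ by two moves, both of which preserve $(*)$. The first is to compress $S$, as a suborbifold of $W_i$, along a disk that meets $\Sigma_i$ at most once and has interior disjoint from $S$. This cuts one complementary region. To the adjacent region it attaches a thickened disk, or a thickened annulus along one of its boundary circles, and this adds no generators.

The second move applies to a component of $S$ that is a sphere meeting $\Sigma_i$ at most three times. By Lemma \ref{lem:trivial} it bounds a trivial ball, and we delete it together with all components inside the ball. The group of the ball minus $\Sigma_i$ is carried by its boundary, so the group of the region outside does not grow.

As usual, after finitely many moves all remaining components are incompressible and have $\chi\leq0$. Since $Q_i$ is small, $S$ is then empty, and $(*)$ gives the lemma.
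\end{proof}

\begin{prop}\label{prop:small}
Let $Q_i$ be small, and choose $t_e\in\mathbb{A}$ for each edge $e$ of $\Sigma_i$. Then there are a number field $k\subset\C$ and a representation $\rho\co\pi_1(E_i)\to SL(2,k)$ with $\operatorname{tr}\rho(x_e)=t_e$ for all $e$. For each prime of $k$, the image of $\rho$ can be conjugated into $SL(2)$ of the local ring at that prime.
\end{prop}

\begin{proof}
Suppose $\Sigma_i$ has $b$ circle components and $a$ other edges. Then $\partial E_i$ has $b$ torus components and $\chi(E_i)=-a/3$. The holonomy of $Q$ gives a representation of $\pi_1(E_i)$, which lifts to $SL(2,\C)$ because it is the holonomy of a hyperbolic structure on an orientable 3-manifold \cite{Culler}. It is irreducible, since its projective image is $\Gamma$ or contains a hyperbolic turnover group. It sends no meridian to $\pm1$. By Thurston's bound \cite[Prop 3.2.1]{CS}, its character lies on a component $X_0$ of the character variety with
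$$\dim X_0\geq b-3\chi(E_i)=a+b.$$

Let $\Theta\co X_0\to\C^{a+b}$ record the traces of the meridians. If $\Theta$ were not proper, some curve in $X_0$ would have an ideal point at which all these traces are finite. By \cite[Thm 2.2.1]{CS}, this ideal point would give an action on a tree with no global fixed vertex, in which every meridian fixes a vertex. This contradicts Lemma \ref{lem:tree}. So $\Theta$ is a proper map of affine varieties, and hence finite. By the dimension bound it is onto.

The representations with meridian traces $t_e$ thus form a non-empty algebraic set defined over $\overline{\Q}$. It has a point $\rho$ over a number field $k$. For any prime of $k$, the elements $\rho(x_e)$ have integral trace, so they fix vertices of the associated tree of lattices. By Lemma \ref{lem:tree}, the image of $\rho$ preserves a lattice.
\end{proof}

\section{Proof of Theorem \ref{mainthm2}}\label{sect:Thm2Proof}

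We first treat the primes of $\OO$ that do not divide $m$. The next proposition is our substitute for reduction modulo such a prime.

\begin{prop}\label{prop:key}
Let $\pp$ be a non-zero prime ideal of $\OO$ with $m\notin\pp$. Then $\Gamma$ has a normal subgroup $N$ with $\pp\subset N\cap P\subset\Lambda$.
\end{prop}

\begin{proof}
Let $p$ be the rational prime in $\pp$. Then $p\nmid m$, and $\pp$ has norm at least $4$.

\textbf{Step 1: traces along the edges.}
We define an odd prime $\ell$ and, for each edge $e$ of $\Sigma$, an angle $\theta_e$ and a divisor $k_e\geq2$ of $n_e$.

If $p$ is odd, let $\ell=p$ and
$$(\theta_e,k_e)=\begin{cases}(0,\ p)&\text{if } p\mid n_e,\\ (\pi/n_e,\ n_e)&\text{otherwise.}\end{cases}$$

If $p=2$, then $m=3$ and $\pp=2\OO$. Let $\ell$ be an odd prime dividing no label. Choose an edge $e_0$ of $\Sigma$ with exactly one end at $v_\infty$, which is possible as $v_\infty$ has odd valence. Let
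$$(\theta_e,k_e)=\begin{cases}(2\pi/3,\ 3)&\text{if } e=e_0,\\ (\pi/2,\ 2)&\text{if $n_e$ is even},\\ (\pi/n_e,\ n_e)&\text{otherwise.}\end{cases}$$

In both cases $k_e=n_e$ for the edges at $v_\infty$. Set $t_e=-2\cos\theta_e\in\mathbb{A}$. An edge of $\Sigma_i$ inherits these data from the edge of $\Sigma$ containing it.

Fix a ring homomorphism $r\co\mathbb{A}\to\Fl$, chosen so that $r(\pp)=0$ if $p$ is odd. It is injective on the roots of unity of order prime to $\ell$, and these include $-1$ and every $\xi_e=\exp(i\theta_e)$. A matrix in $SL(2,\Fl)$ of trace $r(t_e)$ has eigenvalues $-r(\xi_e)^{\pm1}$. So its order in $PGL(2,\Fl)$ is exactly $k_e$, unless $\theta_e=0$ and the matrix is scalar.

\textbf{Step 2: the turnovers.}
Let $B\in\mathcal{B}$, and let $F_B$ be the group of $B-\Sigma$. Write $n_j,\theta_j,t_j$, $j=1,2,3$, for the data at the cone points of $B$, so that $\sum 1/n_j<1$. Let $\sigma_B\co F_B\to SL(2,\Fl)$ be a representation with meridian traces $r(t_j)$.

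We claim that $\sigma_B$ is irreducible. If not, the eigenvalues of the three meridians on a common eigenvector have product $1$. Then, for some choice of signs,
$$\tau=\tfrac{1}{\pi}(\pm\theta_1\pm\theta_2\pm\theta_3)$$
is an odd integer. For odd $p$ this is impossible, since $|\tau|\leq\sum1/n_j<1$.

For $p=2$ we show that $\tau$ is not an integer. If one or three of the $n_j$ are even, then $\tau$ has even denominator. If exactly two are even, say $n_1$ and $n_2$, then $\tau\equiv\pm\theta_3/\pi\not\equiv0$ modulo $\Z$. If all are odd, then $\tau$ is congruent modulo $\Z$ to a number $\pm1/n_1\pm1/n_2\pm1/n_3$. This number has absolute value less than $1$, and it is non-zero because its numerator over $n_1n_2n_3$ is odd. The claim follows.

Being irreducible, $\sigma_B$ is determined up to conjugacy by the three traces. Let $N_B$ be the kernel of $F_B\to PGL(2,\Fl)$. It has finite index. In $F_B/N_B$ the meridians form a flag triple by Lemma \ref{lem:flag}(1), and they have the orders $k_e$.

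\textbf{Step 3: the pieces.}
For each $i$ we construct a homomorphism $\phi_i$ of $\pi_1(E_i)$ with the following properties.
\begin{enumerate}
\item[(a)] It kills every $x_e^{k_e}$, and so is defined on $\pi_1^{orb}(Q_i)$.
\item[(b)] For each $B\subset\partial Q_i$, its restriction to $F_B$ has kernel $N_B$.
\item[(c)] If $i=0$, then $\pp\subset P\cap\ker\phi_0\subset\Lambda$.
\end{enumerate}

If $Q_i$ is large, we apply Proposition \ref{prop:large}. At the vertex corresponding to $B$ we use $N_B$. At a finite vertex we use the quotient of $F_u$ by the relations $x_e^{k_e}=1$. Since $2\leq k_e\leq n_e$, this is a finite non-cyclic subgroup of $PSL(2,\C)$, so Lemma \ref{lem:flag}(1) applies. At $v_\infty$ we use the quotient $P/\pp$, to which Lemma \ref{lem:flag}(2) applies. This gives (a), (b) and (c).

If $Q_i$ is small, take $\rho$ from Proposition \ref{prop:small} with the traces $t_e$. Conjugate it to be integral at the prime determined by $r$, reduce it by $r$, and let $\phi_i$ be the resulting map to $PGL(2,\Fl)$. Properties (a) and (b) follow from Steps 1 and 2.

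It remains to arrange (c) when $Q_0$ is small. The generators $x,y,z$ of $P$ keep their orders under $\phi_0$, so $P\cap\ker\phi_0\subset\Lambda$. We must show that $\pp$ is killed.

\emph{Suppose $p=2$.} Name the generators so that $z$ is the meridian of $e_0$. Then $\rho(x)$ and $\rho(y)$ have trace $-1$, and $\rho(xy)$ has trace $1$. Hence
$$\operatorname{tr}\rho(xy^{-1})=\operatorname{tr}\rho(x)\operatorname{tr}\rho(y)-\operatorname{tr}\rho(xy)=0,$$
and $\phi_0$ kills $(xy^{-1})^2$. In $P$, the element $xy^{-1}$ is a translation by a unit. So $\phi_0$ kills $2\OO=\pp$.

\emph{Suppose $p$ is odd.} The three angles $\theta_e=\pi/n_e$ at $v_\infty$ sum to $\pi$. So the restriction of $\rho$ to $F_{v_\infty}$ has the character of a diagonal representation, and is reducible over $\C$. It therefore gives an action of $P$ on $\C$ by affine maps. The multipliers of $x,y,z$ have the form $\exp(\pm2\pi i/n_e)$ and have product $1$. For each of the three cusp types, this forces them to be the multipliers of the original action of $P$, or all of their complex conjugates. The $t_e$ are real, so we may replace $\rho$ by its complex conjugate before reducing, and assume the former.

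Then $\lambda\in\Lambda$ acts as a translation by some $\beta(\lambda)\in\C$. The map $\beta$ is additive, and it commutes with multiplication by $e^{2\pi i/m}$. So $\beta(\lambda)=\lambda\beta(1)$. In other words, there is a nilpotent matrix $U$ such that each $\lambda\in\Lambda$ is sent to $\pm(1+\lambda U)$. Once $\rho$ has been conjugated to be integral, $U$ is integral too, as we see by taking $\lambda=1$. Since $r(\pp)=0$, the reduction kills $\pp$.

\textbf{Step 4: gluing.}
By (b), the images of the $\phi_i$ form a tree of groups with edge groups $F_B/N_B$. By (a) and van Kampen's theorem, the $\phi_i$ combine to a homomorphism from $\Gamma$ to the fundamental group of this tree of groups. Let $N$ be its kernel. Vertex groups inject, so $N\cap P=P\cap\ker\phi_0$, and (c) finishes the proof.
\end{proof}

When $m$ is $4$ or $6$, the remaining primes can be handled by relabeling the edges at the cusp.

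\begin{lem}\label{lem:smallprimes}
If $m=6$, then $\mu$ is divisible by neither $2$ nor $\sqrt{-3}$. If $m=4$, then $\mu$ is not divisible by $1+i$.
\end{lem}

\begin{proof}
Suppose we replace some labels of $\Sigma$ by divisors that are at least $2$, so that the triple at $v_\infty$ becomes spherical. We obtain a closed orbifold $Q'$ whose group is a quotient of $\Gamma$. Since $Q$ is irreducible and has no bad 2-suborbifold, no sphere meets $\Sigma$ transversely in one point, and a sphere meeting it in two points meets a single edge twice. So $Q'$ has no bad 2-suborbifold, and its isotropy groups inject into $\pi_1^{orb}(Q')$. If $\mu$ dies in the isotropy group of $v_\infty$, then by $\S$\ref{sect:cusps} this isotropy group is all of $\pi_1^{orb}(Q')$.

Let $m=6$. The edge labeled $6$ at $v_\infty$ ends at a finite vertex with labels $(2,2,6)$. If we relabel this edge by $3$, its two ends have isotropy groups $P/2\OO\cong A_4$ and $D_3$. As $D_3$ does not embed in $A_4$, we have $\mu\notin2\OO$. If we relabel it by $2$, the two groups are $P/\sqrt{-3}\,\OO\cong D_3$ and $D_2$. As $D_2$ does not embed in $D_3$, we have $\mu\notin\sqrt{-3}\,\OO$.

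Let $m=4$, and relabel by $2$ the edge or edges labeled $4$ at $v_\infty$. The isotropy group of $v_\infty$ becomes $D_2$. It is abelian, so it kills $[P,P]=(1+i)\OO$. If $\mu\in(1+i)\OO$, then $Q'$ is the quotient of $S^3$ by an orthogonal action of $D_2$ with a fixed point. Thus $\Sigma$ consists of two vertices joined by three edges. The finite vertex of $Q$ then has labels $(2,4,4)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
By Proposition \ref{prop:key} and Lemma \ref{lem:normal}, every prime of $\OO$ that divides $\mu$ also divides $m$. If $m$ is $4$ or $6$, Lemma \ref{lem:smallprimes} excludes these primes as well, so $\mu$ is a unit. If $m=3$, the only such prime is $\sqrt{-3}$.
\end{proof}

\section{Proof of Theorem \ref{mainthm1}}\label{sect:Thm1Proof}

For a hyperbolic knot $K$, let $Z(K)$ be the cyclic group of orientation preserving symmetries that act freely on $K$. The orbifold $Q_T=(S^3-K)/Z(K)$ has a torus cusp. It is a manifold unless $K$ is \emph{periodic}, that is, has a symmetry with an axis disjoint from $K$. We need the following results (see \cite[Thms 4.6 and 1.8]{BBCW}), neither of which has a hypothesis on hidden symmetries.

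\begin{thm}[Boileau, Boyer, Cebanu, and Walsh]\label{thm:BBCW}
Let $K$ and $K'$ be distinct hyperbolic knots with cyclically commensurable complements.
\begin{enumerate}
\item $S^3-K'$ also covers $Q_T$, and the meridians of $K$ and $K'$ project to distinct slopes on the cusp of $Q_T$.
\item If $K$ is periodic, then it is strongly invertible.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
Let $K$ and $K'$ be as in Theorem \ref{thm:BBCW}, and suppose that $K$ has hidden symmetries. The figure 8 knot is the only arithmetic knot \cite{Reid}, so it is alone in its commensurability class, and $K$ is not arithmetic. By Margulis \cite{Margulis}, the commensurator $\Gamma$ of $\GK$ in $PSL(2,\C)$ is a lattice. By \cite[Prop 9.1]{NR}, the orbifold $Q=\Hth/\Gamma$ has a rigid cusp. We use the notation of $\S$\ref{sect:cusps}.

Write $Q_T=\Hth/\Gamma_T$. After conjugating $\Gamma_{K'}$, we have $\GK,\Gamma_{K'}\subset\Gamma_T\subset\Gamma$. The group $P_T=\Gamma_T\cap P$ is a subgroup of $\Lambda$, and it contains linearly independent meridians $\mu$ and $\mu'$ of $K$ and $K'$. Theorem \ref{mainthm2} applies to both.

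\textbf{Case 1: $Q$ has a $S^2(2,3,6)$ or $S^2(2,4,4)$ cusp.}
Here $\mu$ and $\mu'$ are units. Two linearly independent units form a $\Z$-basis of $\OO$, so $P_T=\Lambda$. Since $\Gamma_T=\GK P_T$, the group $\Gamma_T$ is generated by the $\Gamma_T$-conjugates of $\Lambda$. These are all the $\Gamma$-conjugates of $\Lambda$, because $\Gamma=\Gamma_TP$ and $\Lambda$ is normal in $P$. So $\Gamma_T$ is normal in $\Gamma$, contrary to Lemma \ref{lem:normal}.

\textbf{Case 2: $Q$ has a $S^2(3,3,3)$ cusp.}
A strong inversion of $K$ would lift to an element of $P$ of order $2$, and there is none. By Theorem \ref{thm:BBCW}(2), $K$ is not periodic, so $Q_T$ is a manifold. The cover $Q_T\to Q$ has degree $3[\Lambda:P_T]$. By Lemma \ref{lem:degree}, $4$ divides $[\Lambda:P_T]$, and hence also $[\OO:\Z\mu+\Z\mu']$.

On the other hand, $\mu$ and $\mu'$ are units times powers of $\sqrt{-3}$. Exchanging them if necessary, we have $\mu'=3^jw\mu$, where $j\geq0$ and $w\in\OO$ has norm $1$ or $3$. Write $w=a+be^{2\pi i/3}$ with $a,b\in\Z$. Then $|b|\leq2$, and $b\neq0$ by linear independence. Therefore
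$$[\OO:\Z\mu+\Z\mu']=|\mu|^2\cdot3^j\cdot|b|$$
is a power of $3$ or twice a power of $3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
The lens space is not $S^3$, by \cite{GL}, and the core of the surgery generates its fundamental group. So the preimage of the core in $S^3$ is a knot, whose complement is a cyclic cover of $S^3-K$ of degree greater than $1$. The two complements have different volumes, so they are distinct. By Theorem \ref{mainthm1}, $K$ has no hidden symmetries. The class of a hyperbolic knot without hidden symmetries contains at most three knot complements, by \cite[Thm 1.4]{BBCW}.
\end{proof}

\section{Further Remarks}\label{sect:remarks}

Together with \cite[Thm 1.4]{BBCW}, Theorem \ref{mainthm1} shows that two distinct commensurable hyperbolic knot complements are cyclically commensurable if and only if they have no hidden symmetries. It does not bound the number of knot complements in a class with hidden symmetries.

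The cusp type $S^2(2,4,4)$ is the subject of \cite{H2}, whose main theorem states that it does not occur. That paper also considers peripheral lattices that are invariant under rotation, as in Case 1 above. Our proofs do not use its results.

We do not know whether $j>0$ can occur in Theorem \ref{mainthm2}(2). For the cusp $S^2(3,3,3)$, the quotient $P/\sqrt{-3}\,\OO$ is $\Z/3\Z\times\Z/3\Z$. The relation $x^2y^2z^2=1$ holds there, so the generators do not form a flag triple and Proposition \ref{prop:large} does not apply. Settling this case would be a step toward removing smallness from Hoffman's theorem on exceptional surgeries \cite[Thm 1.2]{H}, which we have not done here.

\begin{thebibliography}{99}

\bibitem{BBCW} M. Boileau, S. Boyer, R. Cebanu, and G. S. Walsh, \emph{Knot commensurability and the Berge conjecture}, Geom. Topol. 16 (2012), 625--664.

\bibitem{BBCW2} M. Boileau, S. Boyer, R. Cebanu, and G. S. Walsh, \emph{Knot complements, hidden symmetries and reflection orbifolds}, Ann. Fac. Sci. Toulouse Math. (6) 24 (2015), 1179--1201.

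\bibitem{BLP} M. Boileau, B. Leeb, and J. Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. (2) 162 (2005), 195--290.

\bibitem{BMP} M. Boileau, S. Maillot, and J. Porti, \emph{Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses 15, Soc. Math. France, 2003.

\bibitem{BP} M. Boileau and J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272 (2001).

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{CD} R. Charney and M. Davis, \emph{Singular metrics of nonpositive curvature on branched covers of Riemannian manifolds}, Amer. J. Math. 115 (1993), 929--1009.

\bibitem{Culler} M. Culler, \emph{Lifting representations to covering groups}, Adv. Math. 59 (1986), 64--70.

\bibitem{CS} M. Culler and P. B. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. (2) 117 (1983), 109--146.

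\bibitem{DGH} J. DeBlois, A. Gharagozlou, and N. R. Hoffman, \emph{Knot complements decomposing into prisms}, arXiv:2507.01263.

\bibitem{Dunbar} W. D. Dunbar, \emph{Hierarchies for 3-orbifolds}, Topology Appl. 29 (1988), 267--283.

\bibitem{FM} K. Fujiwara and J. F. Manning, \emph{CAT(0) and CAT($-1$) fillings of hyperbolic manifolds}, J. Differential Geom. 85 (2010), 229--269.

\bibitem{GL} C. McA. Gordon and J. Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. 2 (1989), 371--415.

\bibitem{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. 89 (1987), 1--12.

\bibitem{H} N. R. Hoffman, \emph{Small knot complements, exceptional surgeries, and hidden symmetries}, Algebr. Geom. Topol. 14 (2014), 3227--3258; arXiv:1110.3863.

\bibitem{H2} N. R. Hoffman, \emph{Cusp types of quotients of hyperbolic knot complements}, Proc. Amer. Math. Soc. Ser. B 9 (2022), 336--350; arXiv:2001.05066.

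\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Mondal} P. Mondal, \emph{One-cusped Dehn fillings of the sisters of the Whitehead and $6^2_2$ link complements}, arXiv:2607.08764.

\bibitem{NR} W. D. Neumann and A. W. Reid, \emph{Arithmetic of hyperbolic manifolds}, Topology '90, de Gruyter, 1992, 273--310.

\bibitem{Reid} A. W. Reid, \emph{Arithmeticity of knot complements}, J. London Math. Soc. (2) 43 (1991), 171--184.

\bibitem{RW} A. W. Reid and G. S. Walsh, \emph{Commensurability classes of 2-bridge knot complements}, Algebr. Geom. Topol. 8 (2008), 1031--1057.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Troyanov} M. Troyanov, \emph{Les surfaces euclidiennes \`a singularit\'es coniques}, Enseign. Math. (2) 32 (1986), 79--94.

\end{thebibliography}

\end{document}
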